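\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbf R}
\newcommand{\wS}{\widetilde\Sigma}
\newcommand{\calG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Rec}{\operatorname{Rec}}

\begin{document}

\title[Crossratios, right angles and length spectrum rigidity]{Positive crossratios, right angles and length spectrum rigidity of surfaces without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth metric without focal points on a closed orientable surface of genus at least two is determined by its marked length spectrum, among all smooth Riemannian metrics. The curvature may change sign and the geodesic flow need not be Anosov. We attach to the competing metric a positive crossratio, not known to be continuous, and identify the associated geodesic current with a Liouville current. This leads to a logarithmic inequality for Jacobi fields which forces right angles to be preserved.
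\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Length spectra of surfaces without focal points}
Let $\Sigma$ be a closed oriented surface of genus at least two, with fundamental group $\Gamma$ and universal cover $\wS$. All metrics are Riemannian and $C^\infty$. The \emph{marked length spectrum} $\ell_g$ of a metric $g$ assigns to $\gamma\in\Gamma$ the least length of a loop in its free homotopy class. The problem of recovering $g$ from $\ell_g$ was posed by Burns and Katok \cite{BK} in negative curvature; see \cite{BM}, and the introduction of \cite{CS} for a recent account.

For surfaces there are two rigidity theorems. The first is due to Otal \cite{Otal} and Croke \cite{Croke}. In the form given to it by Croke--Fathi--Feldman \cite{CFF}, it applies when one metric has nonpositive curvature and the other has no conjugate points. The second is due to Guillarmou--Lefeuvre--Paternain \cite{GLP} and applies when both geodesic flows are Anosov. The first uses the sign of the curvature through the Gauss--Bonnet formula, while the second uses uniform hyperbolicity to obtain a smooth conjugacy. They leave open the following classical generalization of nonpositive curvature, where neither tool is available.

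\begin{defn}
A metric has \emph{no focal points} if every non-zero Jacobi field $J$ with $J(0)=0$ satisfies $\frac{d}{dt}\|J(t)\|^2>0$ for all $t>0$.
\end{defn}

Our main result settles the problem for this class.

\begin{thm}\label{thm:main}
Let $g_0$ be a metric without focal points on $\Sigma$, and let $g$ be any metric on $\Sigma$ with $\ell_g=\ell_{g_0}$. Then there is an isometry $(\Sigma,g_0)\to(\Sigma,g)$ isotopic to the identity.
\end{thm}

To our knowledge this is new already when both metrics are without focal points; see \S\ref{ss:example} for such metrics that are neither Anosov nor nonpositively curved. The linearized problem was solved for Anosov surfaces without focal points by Sharafutdinov--Uhlmann \cite{SU}, and their result suggested that a direct integral inequality should exist. Rigidity among all metrics is known for flat two-tori by a theorem of Bangert \cite{Bangert}. Our method does not cover metrics $g_0$ that are only assumed to have no conjugate points.

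\begin{cor}\label{cor:conj}
Let $g_0$ be a metric without focal points on $\Sigma$. If the geodesic flow of a closed orientable Riemannian surface is conjugate to that of $g_0$ by a time-preserving homeomorphism, then this surface is isometric to $(\Sigma,g_0)$.
\end{cor}

\subsection*{The crossratio of an arbitrary metric}
The metric $g$ in Theorem~\ref{thm:main} may have conjugate points, so a boundary point can carry several Busemann functions and no conjugacy of flows is given. We overcome this with an idea of Burger--Iozzi--Parreau--Pozzetti \cite{BIPP}, developed there for maximal representations over real closed fields. They show that a crossratio needs neither to be continuous nor to be defined everywhere in order to produce a geodesic current: positivity on one $\Gamma$-invariant subset of the circle suffices. We apply this to the orbit of a single minimizing ray of $g$. The resulting current is the Liouville current of $g_0$, and this bounds Liouville measures of rectangles in terms of $g$-distances.

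Order replaces regularity a second time, when we differentiate this bound. Call a bi-infinite minimizing geodesic of $\wS$ a \emph{line}.

\begin{thm}\label{thm:derivative}
In the situation of Theorem~\ref{thm:main}, for almost every $g_0$-geodesic $a$ in $\wS$ there is a unique $g$-line $\hat a$ with the same endpoints. The map $a\mapsto\hat a$ is approximately differentiable almost everywhere, and its derivative multiplies Wronskians of Jacobi fields by a factor $\omega\ge1$.
\end{thm}

In negative curvature, the relation between crossratios and the symplectic form goes back to Otal \cite{Otal2} and Hamenst\"adt \cite{Ham}.

\subsection*{Right angles}
Like Otal, we compare the angle between two geodesics $a,b$ with the angle $\sigma$ between $\hat a,\hat b$. However, we use only perpendicular pairs, and no triangles. When $b$ slides along $a$ with unit speed, the point $\hat a\cap\hat b$ moves along $\hat a$ with a speed $p$ whose mean is at most $1$. From Theorem~\ref{thm:derivative} we derive
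\begin{equation}\label{eq:key}
\frac12\int\log p\,d\nu+\int\log\sin\sigma\,d\nu\ \ge\ 0,
\end{equation}
where $\nu$ is the Liouville probability measure of $g_0$. Both terms are nonpositive, so $p=1$ and $\sigma=\pi/2$. The absence of focal points enters as the statement that two weights in an application of Jensen's inequality are nonnegative.

\subsection*{Flat geodesics}
The argument gives no information along \emph{flat} geodesics, those on which the curvature vanishes identically. We therefore need the following.

\begin{thm}\label{thm:flat}
On a closed connected oriented Riemannian surface whose curvature is not identically zero, the unit vectors tangent to flat geodesics have Liouville measure zero.
\end{thm}

\begin{cor}\label{cor:ergodic}
The geodesic flow of a metric without focal points on $\Sigma$ is ergodic for the Liouville measure.
\end{cor}

The question of ergodicity goes back to Pesin \cite{Pesin}; the earlier results that we know of assume that the negatively curved region has finitely many components \cite{WLW}. We prove Theorem~\ref{thm:flat} by smoothing an invariant function in the base and comparing its angular modes with the operators of Guillemin--Kazhdan \cite{GK}. We recall having seen this combination in recent work on triangular billiards, and claim no originality for the device.

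\subsection*{Structure of the paper}
Preliminaries and a lower bound for Liouville measures of thin rectangles are in \S\ref{sec:prelim}. Theorem~\ref{thm:flat} is proved in \S\ref{sec:flat}. In \S\ref{sec:cr} we construct the crossratio and obtain an upper bound for the same measures. The two bounds give Theorem~\ref{thm:derivative} in \S\ref{sec:derivative}. We prove \eqref{eq:key} in \S\ref{sec:right}, and deduce Theorem~\ref{thm:main} and the corollaries in \S\ref{sec:appl}.

\section{On lines and surfaces without focal points}\label{sec:prelim}

We collect here the classical facts that we use, and then estimate the Liouville measure of the set of geodesics lying between two nearby ones. Except in \S\ref{ss:flat}, the metrics $g_0$ and $g$ are as in Theorem~\ref{thm:main}, and $d_0$ and $d$ are the induced distances on $\wS$.

\subsection{Lines}
An auxiliary hyperbolic metric identifies the Gromov boundary $\partial\Gamma$ of both distances with an oriented circle. We write $I_{(x,y)}$ for the open positively oriented arc from $x$ to $y$. Geodesics are oriented and have unit speed. The following facts go back to Morse \cite{Morse}.

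A line $a$ of either metric has distinct endpoints $a_-,a_+\in\partial\Gamma$, which depend continuously on $a$, and any two distinct boundary points are joined by a line. There is $D_0$ such that two lines with the same endpoints, of either metric, are at Hausdorff $d_0$-distance at most $D_0$. Two lines of the same metric with different images meet at most once, and then transversally. A line $a$ bounds a left and a right half-plane, which correspond to the \emph{left arc} $I_{(a_+,a_-)}$ and the \emph{right arc} $I_{(a_-,a_+)}$.

We write $a\prec b$ if $(a_-,a_+,b_+,b_-)$ is a positively oriented quadruple of distinct points, and we then set
\[
\Rec(a,b):=I_{(b_-,a_-)}\times I_{(a_+,b_+)}.
\]
If $a\prec b$ are lines of the same metric, then $b$ lies in the open left half-plane of $a$.

Finally, by a theorem of Furman \cite{Furman}, the equality $\ell_g=\ell_{g_0}$ implies that
\begin{equation}\label{eq:rough}
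d-d_0\ \text{ is bounded on }\wS\times\wS.
\end{equation}

\subsection{Jacobi fields and the Liouville current}
From now on a \emph{Jacobi field} is a real solution of $J''+KJ=0$ along a geodesic, identified with $J$ times the left unit normal. The geodesics close to a geodesic $a$ are parametrized by a surface transverse to the geodesic flow, whose tangent plane at $a$ is the space of Jacobi fields. We write
\[
b_n-a_n\sim\eps_nJ
\]
if $a_n,b_n\to a$, $\eps_n\to0^+$ and $(b_n-a_n)/\eps_n\to J$ in a chart. In this case the signed distance from $b_n(t)$ to $a_n$, divided by $\eps_n$, converges to $J$ in $C^1$ on compact intervals.

The absence of focal points has the following standard consequences for $(\wS,g_0)$; see \cite{Eb1,Eb2,Pesin}.
\begin{enumerate}
\item[(F1)] Every geodesic is a line. For each $P\in\wS$, sending a ray from $P$ to its endpoint is a homeomorphism $T^1_P\wS\to\partial\Gamma$.
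\item[(F2)] The functions $d_0(Q,\cdot)^2$ are strictly convex along geodesics. In particular distinct perpendiculars to a geodesic are disjoint, and they realize the distance to it.
\item[(F3)] Along each geodesic, the Jacobi fields with $J(0)=1$ and $J(T)=0$ converge, as $T\to-\infty$ and $T\to+\infty$ respectively, to positive Jacobi fields $u$ and $w$ with $u'\ge0\ge w'$. The quotients $u'/u$ and $w'/w$ are bounded measurable functions on $T^1\Sigma$.
\end{enumerate}

\begin{defn}
A $g_0$-geodesic is \emph{regular} if $u\to\infty$, $w\to0$ as $t\to+\infty$, and $u\to0$, $w\to\infty$ as $t\to-\infty$. Along a regular geodesic we rescale $u$ and $w$ so that
\[
u'w-uw'=1.
\]
\end{defn}

Let $\calG$ be the surface of oriented $g_0$-geodesics in $\wS$. Its Liouville measure is given by the Wronskian; on the geodesics crossing a curve at arclength $t$ with angle $\theta$ it reads $\sin\theta\,d\theta\,dt$. Its image under $a\mapsto(a_-,a_+)$ is a \emph{geodesic current} $\mu_0$, that is, a Radon measure on pairs of distinct boundary points that is invariant under $\Gamma$ and under the flip.

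For a current $\mu$ and $\gamma\neq e$, let $i(\mu,\gamma)$ be the measure of a fundamental domain for $\langle\gamma\rangle$ in $I_{(\gamma_+,\gamma_-)}\times I_{(\gamma_-,\gamma_+)}$. Integrating $\sin\theta\,d\theta\,dt$ over one period of an axis gives
\begin{equation}\label{eq:crofton}
i(\mu_0,\gamma)=2\ell_{g_0}(\gamma).
\end{equation}

\subsection{Thin rectangles}

\begin{lem}\label{lem:cone}
Let $a\in\calG$ be regular and let $J=\lambda u+\kappa w$ with $\lambda,\kappa>0$.
\begin{enumerate}
\item If $a_n,b_n\to a$ and $b_n-a_n\sim\eps_nJ$, then $a_n\prec b_n$ for large $n$.
\item If $b_n-a\sim\eps_nJ$, then $\liminf_n\eps_n^{-2}\mu_0(\Rec(a,b_n))\ge\lambda\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c\in\calG$, and consider a ray issuing from a point $P$ of the open left half-plane of $c$, along which the distance to $c$ has positive initial derivative. We claim that its endpoint lies in the open left arc of $c$. Otherwise, by (F1), its initial vector is a limit of initial vectors of segments from $P$ to points $Q\in c$. On the perpendicular from $c$ to $P$, the convex function $d_0(Q,\cdot)^2$ is critical at the foot, and hence increasing at $P$. Thus the distance to $c$ initially decreases along each segment $[P,Q]$. In the limit its derivative is nonpositive, a contradiction.

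Since $J\to\infty$ at both ends, there are $t_\pm$ with $J'(t_-)<0<J'(t_+)$. For large $n$ the claim applies to $c=a_n$, both for the forward ray of $b_n$ from $b_n(t_+)$ and for its backward ray from $b_n(t_-)$. So both endpoints of $b_n$ lie in the open left arc of $a_n$. As the endpoints of $a_n$ and $b_n$ converge to those of $a$, this proves (1).

For (2), use a chart that identifies a neighbourhood of $a$ with a neighbourhood of $0$ in $T_a\calG$. If $0<\lambda'<\lambda$ and $0<\kappa'<\kappa$, then by (1) the geodesic $e_n$ with coordinate $\eps_n(\lambda'u+\kappa'w)$ satisfies $a\prec e_n\prec b_n$ for large $n$. Its pair of endpoints is then in $\Rec(a,b_n)$. The fields $\lambda'u+\kappa'w$ fill a parallelogram of area $\lambda\kappa$, and Fatou's lemma concludes the proof.
\end{proof}

\section{Flat geodesics}\label{sec:flat}

In this section we prove Theorem~\ref{thm:flat} and deduce that almost every $g_0$-geodesic is regular.

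\subsection{Proof of Theorem~\ref{thm:flat}}\label{ss:flat}
Let $M$ be the surface and $K$ its curvature. On $T^1M$, let $X$ be the geodesic vector field, $V$ the generator of the rotations $v\mapsto e^{i\theta}v$, and $H=[V,X]$. The flow of $H$ transports $v$ parallelly in the direction $iv$. These fields preserve the Liouville measure, and $[X,H]=KV$.

Write $f=\sum_kf_k$ for the Fourier decomposition of a function along the fibres, and $\|\cdot\|$ for the $L^2$ norm. The operators $\eta_\pm=\frac12(X\mp iH)$ shift the mode by $\pm1$, and for smooth $f_k$ one has \cite{GK}
\begin{equation}\label{eq:GK}
\|\eta_+f_k\|^2-\|\eta_-f_k\|^2=-\frac k2\int K|f_k|^2.
\end{equation}

Let $h$ be the characteristic function of the set of vectors tangent to flat geodesics, so that $Xh=0$. Let $E\subset M$ be the compact set where $K$ vanishes to infinite order. The derivatives of a smooth function vanish almost everywhere on its zero set, so $\{K=0\}\smallsetminus E$ is null. Hence $h$ vanishes almost everywhere outside the fibres over $E$. By Taylor's formula, $K=O(\eps^\infty)$ on the $\eps$-neighbourhood of $E$, that is, $K=O(\eps^N)$ there for every $N$.

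\smallskip
(1) \emph{Smoothing.} For $z\in\bR^2$ let $\psi_z$ be the time one map of $z_1X+z_2H$. Let $\chi\ge0$ be smooth, radial, of integral one and supported in the unit disc. For small $\eps>0$ set
\[
f:=\int_{\bR^2}\eps^{-2}\chi(z/\eps)\;h\circ\psi_z\,dz .
\]
Then $f\to h$ in $L^2$ as $\eps\to0$, and $f$ is supported over the $\eps$-neighbourhood of $E$. The smoothing commutes with rotations, and for $v\in T^1_PM$
\[
f_k(v)=\int_M k_\eps(P,Q)\,h_k(\Pi_{PQ}v)\,dQ .
\]
Here $\Pi_{PQ}$ is parallel transport along the short geodesic, and $k_\eps$ is a smooth kernel, supported on pairs at distance at most $\eps$, whose derivatives of order $j$ are $O(\eps^{-2-j})$.

When $v$ moves along $X$ or $H$, the vector $\Pi_{PQ}v$ rotates at a rate that depends smoothly on $(v,Q)$ and vanishes for $Q=P$. This rate is thus $O(\eps)$. Therefore $f_k$ is smooth, and Schur's test gives
\begin{equation}\label{eq:schur}
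\|\eta_\pm f_k\|\le C(\eps^{-1}+|k|\eps)\|h_k\|,\qquad
\|f_k\|_{H^2}\le C(\eps^{-1}+|k|)^2\|h_k\|.
\end{equation}

\smallskip
(2) \emph{The function $f$ is almost invariant.} Let $\varphi$ be smooth and $|z|\le\eps$. Since $Xh=0$ and $\psi_z$ preserves the measure,
\[
\int(h\circ\psi_z)\,X\varphi=\int h\,\big((\psi_z)_*X-X\big)(\varphi\circ\psi_z^{-1}).
\]
Moreover $(\psi_z)_*X-X=z_2\int_0^1(\psi_{sz})_*(KV)\,ds$, which is $O(\eps^\infty)$ over $E$. Hence
\[
\Big|\int f\,X\varphi\Big|\le O(\eps^\infty)\,\|\varphi\|_{H^1}.
\]
We take for $\varphi$ the complex conjugate of $(Xf)_{k+1}=\eta_+f_k+\eta_-f_{k+2}$ and use the second bound in \eqref{eq:schur}. This gives
\begin{equation}\label{eq:almost}
\|\eta_+f_k+\eta_-f_{k+2}\|=O(\eps^\infty)\quad\text{uniformly for }0\le k\le\eps^{-2}.
\end{equation}

\smallskip
(3) \emph{Comparison of modes.} Since $\sum\|h_k\|^2<\infty$, there is a sequence of even integers $n\to\infty$ with $n\|h_n\|^2\to0$. Take $\eps=n^{-1/2}$. By \eqref{eq:GK}, $\|\eta_+f_k\|=\|\eta_-f_k\|+O(\eps^\infty)$ uniformly for $0\le k\le n$. We alternate this with \eqref{eq:almost} for $k=0,2,\dots,n-2$, and then use the first bound in \eqref{eq:schur}:
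\[
\|\eta_+f_0\|\le\|\eta_+f_n\|+O(\eps^\infty)\le 2C\sqrt n\,\|h_n\|+O(\eps^\infty)\longrightarrow0 .
\]
Thus $\eta_+h_0=0$ as a distribution. The fibre average $h_0$ is a real function on $M$, so it is constant. It vanishes on the non-empty open set $\{K\ne0\}$, and hence $h=0$ almost everywhere. \qed

\subsection{Regular geodesics}

\begin{cor}\label{cor:regular}
Almost every $g_0$-geodesic is regular.
\end{cor}

\begin{proof}
The forward and backward Birkhoff averages of $u'/u\ge0$ agree almost everywhere. On the invariant set where they vanish, $u'/u$ has integral zero. So $u$ is constant along almost every orbit in that set, and such an orbit is flat. By Theorem~\ref{thm:flat} the averages of $u'/u$ are positive almost everywhere. In the same way those of $w'/w$ are negative almost everywhere.
\end{proof}

\section{The positive crossratio of an arbitrary metric}\label{sec:cr}

The aim of this section is Proposition~\ref{prop:exchange}, which bounds the Liouville current of $g_0$ by means of the distance $d$.

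\subsection{Positive crossratios}
Let $Y\subset\partial\Gamma$ be non-empty and $\Gamma$-invariant. Following \cite{BIPP}, a \emph{positive crossratio} on $Y$ is a nonnegative $\Gamma$-invariant function on positively oriented quadruples in $Y$ such that
\begin{equation}\label{eq:CR}
\begin{gathered}
{}[x_1,x_2,x_3,x_4]=[x_3,x_4,x_1,x_2],\\
[x_1,x_2,x_4,x_5]=[x_1,x_2,x_3,x_5]+[x_1,x_3,x_4,x_5].
\end{gathered}
\end{equation}
The \emph{period} $\per(\gamma)$ of $\gamma\neq e$ is the limit of $[s,x,\gamma x,t]$ as $s\to\gamma_-$ and $t\to\gamma_+$ in $Y$. It exists and does not depend on $x\in Y\cap I_{(\gamma_-,\gamma_+)}$ \cite[\S3.3]{BIPP}.

\begin{thm}[{\cite[Theorem 1.6 and Proposition 4.3]{BIPP}}]\label{thm:BIPP}
For every positive crossratio on $Y$ there is a geodesic current $\mu$ with the following properties.
\begin{enumerate}
\item $i(\mu,\gamma)=\per(\gamma)$ for all $\gamma\neq e$.
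\item For every positively oriented quadruple $(x_1,x_2,x_3,x_4)$ in $\partial\Gamma$, the measure $\mu(I_{(x_4,x_1)}\times I_{(x_2,x_3)})$ is the supremum of $[y_1,y_2,y_3,y_4]$ over the positively oriented quadruples in $Y$ with $y_4,y_1\in I_{(x_4,x_1)}$ and $y_2,y_3\in I_{(x_2,x_3)}$.
\end{enumerate}
\end{thm}

We will also use Otal's theorem that a current $\mu$ is determined by the numbers $i(\mu,\gamma)$ \cite[Th\'eor\`eme 2]{Otal}.

\subsection{Crossratios of rays}
For minimizing $g$-rays $r_1,r_2$ with distinct endpoints set
\[
\beta(r_1,r_2):=\lim_{t\to\infty}\big(d(r_1(t),r_2(t))-2t\big).
\]
The expression is nonincreasing in $t$ by the triangle inequality, and it is bounded below because the endpoints differ. For four rays whose endpoints are distinct and positively oriented, define
\[
[r_1,r_2,r_3,r_4]:=\beta(r_1,r_3)+\beta(r_2,r_4)-\beta(r_1,r_2)-\beta(r_3,r_4).
\]
The identities \eqref{eq:CR} for rays are immediate.

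This quantity is nonnegative. Indeed, minimizing segments from $r_1(t)$ to $r_3(t)$ and from $r_2(t)$ to $r_4(t)$ subconverge to lines that cross transversally. So the segments meet for arbitrarily large $t$, and we apply the triangle inequality at the common point. By \eqref{eq:CR} it follows that the crossratio does not increase when the four rays are replaced by rays whose endpoints satisfy $y_4,y_1\in I_{(x_4,x_1)}$ and $y_2,y_3\in I_{(x_2,x_3)}$, where $x_j$ is the endpoint of $r_j$.

Fix a minimizing $g$-ray $r$ whose endpoint $y$ has trivial stabilizer. Assigning the ray $\gamma r$ to the point $\gamma y$, we obtain a positive crossratio on the countable set $Y=\Gamma y$.

\begin{lem}\label{lem:same}
The current associated to this crossratio is $\mu_0$.
\end{lem}

\begin{proof}
Let $(\cdot|\cdot)$ be the Gromov product of $d$ at a base point $o$. Up to a uniformly bounded error,
\[
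[x_1,x_2,x_3,x_4]=2\big((x_1|x_2)+(x_3|x_4)-(x_1|x_3)-(x_2|x_4)\big).
\]
Fix $\gamma\ne e$ and $x\in Y\cap I_{(\gamma_-,\gamma_+)}$. By \eqref{eq:CR}, $n\per(\gamma)$ is the limit of $[s,x,\gamma^nx,t]$. As $n\to\infty$, using \eqref{eq:rough}, we get
\[
n\per(\gamma)=2(\gamma^nx|\gamma_+)+O(1)=2d(o,\gamma^no)+O(1)=2n\ell_{g_0}(\gamma)+O(1).
\]
So $\per(\gamma)=2\ell_{g_0}(\gamma)$. The lemma follows from \eqref{eq:crofton} and Otal's theorem.
\end{proof}

\begin{prop}\label{prop:exchange}
Let $c_1\prec c_2$ be $g$-lines. For $j=1,2$ let $P_j,Q_j$ be points of $c_j$, with $P_j$ preceding $Q_j$. Then
\[
\mu_0(\Rec(c_1,c_2))\le d(P_1,Q_2)+d(P_2,Q_1)-d(P_1,Q_1)-d(P_2,Q_2).
\]
\end{prop}

\begin{proof}
Let $r_1,r_4$ be the backward rays of $c_1,c_2$ from $P_1,P_2$, and let $r_2,r_3$ be their forward rays from $Q_1,Q_2$. Theorem~\ref{thm:BIPP}(2), Lemma~\ref{lem:same} and the monotonicity observed above give
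\[
\mu_0(\Rec(c_1,c_2))\le[r_1,r_2,r_3,r_4].
\]
Since $c_1,c_2$ are lines, $\beta(r_1,r_2)=d(P_1,Q_1)$ and $\beta(r_3,r_4)=d(P_2,Q_2)$. Finally $\beta(r_1,r_3)\le d(P_1,Q_2)$ and $\beta(r_2,r_4)\le d(P_2,Q_1)$.
\end{proof}

\section{Differentiating the correspondence between lines}\label{sec:derivative}

Theorem~\ref{thm:derivative} is the combination of Propositions~\ref{prop:diff} and~\ref{prop:wronskian} below. We use two facts on approximate derivatives \cite[3.1.4, 3.1.16]{Federer}. A measurable map with partial derivatives almost everywhere is approximately differentiable almost everywhere. Such a map agrees with $C^1$ maps outside sets of arbitrarily small measure.

\subsection{Existence of the derivative}

\begin{prop}\label{prop:diff}
For almost every $a\in\calG$ the following hold.
\begin{enumerate}
\item There is a unique $g$-line $\hat a$ from $a_-$ to $a_+$.
\item Every $g$-line with both endpoints in the closed left arc of $a$ lies in the closed left half-plane of $\hat a$, and likewise on the right.
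\item The map $b\mapsto\hat b$ is approximately differentiable at $a$.
\end{enumerate}
\end{prop}

\begin{proof}
By Corollary~\ref{cor:regular} it suffices to work near a regular geodesic $a_0$. Choose a $g$-line $e$ whose endpoints separate those of $a_0$. For $b$ in a small compact neighbourhood $N$ of $a_0$, each $g$-line from $b_-$ to $b_+$ crosses $e$ once. It is described by the position $s$ and the angle $\theta\in(0,\pi)$ of the crossing. Limits of such lines again cross $e$ transversally, so the triples $(b,s,\theta)$ form a compact subset of $N\times\bR\times(0,\pi)$. For each $b$ let $F(b)=(s(b),\theta(b))$ be the lexicographically smallest pair. This is a Borel map, and we also write $F(b)$ for the corresponding line.

Two disjoint lines in this compact family satisfy $|\Delta\theta|\le C|\Delta s|$. Indeed, take a sequence of pairs with $|\Delta\theta|/|\Delta s|\to\infty$. Along a subsequence, either they converge to two transverse lines, or their rescaled difference converges to a Jacobi field with a simple zero. In both cases the two lines of a pair eventually meet.

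Choose coordinates near $a_0$ whose axes have directions $2u+w$ and $u+2w$ at $a_0$. By Lemma~\ref{lem:cone}(1), after shrinking $N$, every coordinate segment is totally ordered by $\prec$. Along such a segment the lines $F(b)$ are disjoint and ordered. Hence $s$ is monotone and $\theta$ has bounded variation. So $F$ has partial derivatives almost everywhere, and it is approximately differentiable almost everywhere.

Let $a$ be a regular point of approximate differentiability. Then there are $c_n$ with $a-c_n\sim\eps_n(u+w)$ and $F(c_n)\to F(a)$. By Lemma~\ref{lem:cone}(1), $c_n\prec a$ for large $n$, so the closed left arc of $a$ lies in the open left arc of $c_n$. A $g$-line with both endpoints in the former thus lies to the left of $F(c_n)$. In the limit it lies in the closed left half-plane of $F(a)$. The same argument applies on the right. A $g$-line from $a_-$ to $a_+$ lies in both closed half-planes, and so equals $F(a)$. All three statements follow.
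\end{proof}

By uniqueness, $a\mapsto\hat a$ commutes with $\Gamma$ and with the reversal of orientation. Its approximate derivative is a linear map $D_a$ from Jacobi fields along $a$ to Jacobi fields along $\hat a$, which is measurable and equivariant in $a$. We set
\[
U:=D_au,\qquad W:=D_aw,\qquad\omega:=U'W-UW'.
\]

\begin{lem}\label{lem:energy}
For almost every $a$ the fields $U$ and $W$ are positive. Moreover, for all $\lambda,\kappa>0$ and every smooth $\chi\colon[-T,T]\to\bR$ with $\chi(-T)=0$ and $\chi(T)=1$,
\begin{equation}\label{eq:energy}
\lambda\kappa\le\int_{-T}^T(\chi')^2(\lambda U+\kappa W)^2 .
\end{equation}
\end{lem}

\begin{proof}
Put $J=\lambda U+\kappa W$. Approximate differentiability provides geodesics $b_n$ with
\[
b_n-a\sim\eps_n(\lambda u+\kappa w)\qquad\text{and}\qquad\hat b_n-\hat a\sim\eps_nJ.
\]
Since $\hat a\prec\hat b_n$ for large $n$, we have $J\ge0$. As $\lambda,\kappa>0$ are arbitrary, $U,W\ge0$.

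In Fermi coordinates along $\hat a([-T,T])$, the line $\hat b_n$ is the graph of a function $y_n$ with $y_n/\eps_n\to J$ in $C^1$. If $f_n\to f$ in $C^1$, the graph of $\eps_nf_n$ has length
\[
2T+\tfrac12\eps_n^2\,\mathcal I(f,f)+o(\eps_n^2),\qquad\text{where }\ \mathcal I(f_1,f_2)=\int_{-T}^T(f_1'f_2'-Kf_1f_2).
\]
We apply Proposition~\ref{prop:exchange} to the endpoints of the graphs of $0$ and $y_n$. These two graphs are minimizing, and the two diagonal distances are at most the lengths of the graphs of $\chi y_n$ and $(1-\chi)y_n$. Together with Lemma~\ref{lem:cone}(2) this gives
\[
\lambda\kappa\le-\mathcal I\big(\chi J,(1-\chi)J\big)=\int_{-T}^T(\chi')^2J^2-\Big[\chi(1-\chi)JJ'\Big]_{-T}^T,
\]
where we used $J''=-KJ$. The boundary term vanishes, which proves \eqref{eq:energy}.

If $U$ were identically zero, letting $\lambda\to\infty$ would contradict \eqref{eq:energy}; similarly for $W$. A nonnegative Jacobi field that is not identically zero is positive.
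\end{proof}

\subsection{The crossing point of two perpendiculars}\label{ss:crossing}
Let $\phi_t$ denote the geodesic flow of either metric, and $\pi$ the footpoint projection. For a $g_0$-unit vector $v$ let $a$ and $b$ be the geodesics tangent to $v$ and $iv$. By (F1) their endpoints are linked. Hence for almost every $v$ the point
\[
R(v):=\hat a\cap\hat b
\]
is defined. The map $R$ is measurable and $\Gamma$-equivariant, and $R(iv)=R(v)$.

The point $R(v)$ is within $d_0$-distance $D_0$ of some $a(t)$ and some $b(s)$. By (F2), $|t|\le d_0(a(t),b(s))\le2D_0$. Therefore
\begin{equation}\label{eq:near}
d_0(R(v),\pi(v))\le3D_0 .
\end{equation}

Along almost every $a$, define $\tau(t)$ for almost all $t$ by $\hat a(\tau(t))=R(\phi_tv)$. Let $b_t$ be the geodesic tangent to $i\phi_tv$. For $t<t'$, the geodesic $b_{t'}$ lies to the right of $b_t$ by (F2). By Proposition~\ref{prop:diff}(2), $\hat b_{t'}$ then lies in the closed right half-plane of $\hat b_t$. Since $\hat a$ crosses $\hat b_t$ from left to right, $\tau$ is nondecreasing. By \eqref{eq:rough} and \eqref{eq:near} there is a constant $C_0$, independent of $a$, such that
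\begin{equation}\label{eq:drift}
|\tau(t')-\tau(t)-(t'-t)|\le C_0 .
\end{equation}

\begin{prop}\label{prop:wronskian}
For almost every $a$ we have $\omega\ge1$.
\end{prop}

\begin{proof}
The quotients
\begin{equation}\label{eq:AB}
A:=\frac{U(\tau(t))}{u(t)},\qquad B:=\frac{W(\tau(t))}{w(t)}
\end{equation}
depend only on $\phi_tv$, and define positive measurable functions on $T^1\Sigma$. By Poincar\'e recurrence, along almost every orbit $A/B$ stays in a compact subset of $(0,\infty)$ for some sequences of times tending to $+\infty$ and to $-\infty$. Now $u/w$ runs from $0$ to $\infty$, and $U/W$ is monotone because $(U/W)'=\omega/W^2$. Hence $U/W$ also runs from $0$ to $\infty$.

Thus $\chi=U/(U+W)$ increases from $0$ to $1$ on $\bR$. We have $\chi'=\omega/(U+W)^2$, so
\[
\int_\bR(\chi')^2(U+W)^2=\omega\int_\bR\chi'=\omega .
\]
Normalize $\chi$ affinely on $[-T,T]$, apply \eqref{eq:energy} with $\lambda=\kappa=1$, and let $T\to\infty$.
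\end{proof}

\section{Right angles are preserved}\label{sec:right}

Let $p(v)$ be the derivative at $t=0$ of the monotone function $\tau$, and let $\sigma(v)\in(0,\pi)$ be the angle from $\hat a$ to $\hat b$ at $R(v)$. These are measurable functions, defined $\nu$-almost everywhere on $T^1\Sigma$. This section is devoted to the following.

\begin{prop}\label{prop:right}
We have $p=1$ and $\sigma=\pi/2$ almost everywhere.
\end{prop}

\subsection{Exchanging the two perpendiculars}
By \eqref{eq:drift} we have $\int_0^Tp(\phi_tv)\,dt\le T+C_0$. Integrating over $v$ and letting $T\to\infty$ gives
\begin{equation}\label{eq:mean}
\int p\,d\nu\le1 .
\end{equation}

Let $N_v=u'(0)w-w'(0)u$ be the Jacobi field along $a$ with $N_v(0)=1$ and $N_v'(0)=0$. Its two coefficients are nonnegative by (F3), so $D_aN_v$ is positive on all of $\hat a$. Define
\[
j(v):=(D_aN_v)(\tau(0)),\qquad\alpha:=u'w .
\]
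Then $1-\alpha=-uw'$, and with the notation \eqref{eq:AB}
\begin{equation}\label{eq:convex}
j=(1-\alpha)A+\alpha B,\qquad0\le\alpha\le1 .
\end{equation}

\begin{lem}\label{lem:swap}
For almost every $v$ we have $j(v)=p(iv)\sin\sigma(v)$. In particular $p>0$ almost everywhere.
\end{lem}

\begin{proof}
Transport $v$ parallelly along $b$ for time $\eps$, and let $a_\eps$ be the geodesic tangent to the resulting vector. The variation field of $a_\eps$ at $\eps=0$ is $N_v$. The map $a\mapsto\hat a$ agrees with $C^1$ maps on sets that exhaust $\calG$ up to measure zero. We apply Fubini's theorem and the Lebesgue density theorem along the orbits of $H$. It follows that, for almost every $v$, the curve $\eps\mapsto\hat a_\eps$ has approximate derivative $D_aN_v$ at $0$.

The point $\hat a_\eps\cap\hat b$ is $R(\phi_\eps(iv))$, so it moves along $\hat b$ with speed $p(iv)$. The component of its velocity normal to $\hat a$ is therefore $p(iv)\sin\sigma(v)$. This component is also the value of $D_aN_v$ at $R(v)$.
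\end{proof}

\subsection{A logarithmic inequality}
The next lemma involves one geodesic at a time, and we need it for a second parametrization besides $\tau$. By a \emph{clock} we mean a measurable equivariant map that assigns to almost every $v$ a point of $\hat a$, in such a way that the parameter $\bar\tau(t)$ of the image of $\phi_tv$ is nondecreasing, with positive derivative almost everywhere. Replacing $\tau$ by $\bar\tau$ defines functions $\bar p,\bar\jmath,\bar A,\bar B$, and \eqref{eq:convex} still holds for them.

\begin{lem}\label{lem:log}
For a clock, put $G=\log\bar\jmath-\frac12\log\bar p$. If the positive part of $G$ is integrable, then $G$ is integrable and $\int G\,d\nu\ge0$.
\end{lem}

\begin{proof}
We drop the bars. By \eqref{eq:convex} and the concavity of the logarithm,
\begin{equation}\label{eq:jensen}
\log j\ge(1-\alpha)\log A+\alpha\log B=\tfrac12\log(AB)-\big(\alpha-\tfrac12\big)\log\frac AB .
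\end{equation}
Consider the measurable function on $T^1\Sigma$
\[
\Phi:=\tfrac12\,uw\,\log\frac AB=\tfrac12\,uw\Big(\log\frac UW\circ\tau-\log\frac uw\Big).
\]
We have
\[
(uw)'=2\alpha-1,\qquad\Big(\log\frac uw\Big)'=\frac1{uw},\qquad\Big(\log\frac UW\Big)'=\frac\omega{UW}.
\]
Along almost every orbit $\Phi$ has locally bounded variation. The singular part of its derivative is nonnegative, because $\tau$ is nondecreasing. The absolutely continuous part is
\[
\Phi'=\big(\alpha-\tfrac12\big)\log\frac AB+\tfrac12\Big(\frac{\omega p}{AB}-1\Big).
\]
We add this to \eqref{eq:jensen}, and use $z-1\ge\log z$ and Proposition~\ref{prop:wronskian}:
\[
\log j+\Phi'\ \ge\ \tfrac12\Big(\log(AB)+\frac{\omega p}{AB}-1\Big)\ \ge\ \tfrac12\log(\omega p)\ \ge\ \tfrac12\log p .
\]
Hence, for each $T>0$ and almost every $v$,
\[
\frac1T\int_0^TG(\phi_tv)\,dt\ \ge\ \frac{\Phi(v)-\Phi(\phi_Tv)}T .
\]
As $T\to\infty$ the right side tends to $0$ in measure, since $\nu$ is an invariant probability measure. By Birkhoff's theorem the left side converges almost everywhere to a function with values in $[-\infty,\infty)$, whose integral is $\int G\,d\nu$. This limit is therefore nonnegative, and the lemma follows.
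\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:right}]
We first show that $\log j$ is integrable. Its positive part is integrable by Lemma~\ref{lem:swap} and \eqref{eq:mean}. Fix $L>2C_0$ and consider the clock
\[
\bar\tau(t):=\frac1L\int_t^{t+L}\tau(s)\,ds .
\]
By \eqref{eq:drift}, $\frac12\le\bar p\le\frac32$ and $\bar\tau-\tau$ is bounded. If $K\ge-k^2$, a Jacobi field $J$ that is positive on all of $\bR$ satisfies $|J'/J|\le k$, by Riccati comparison. Applied to $D_aN_v$, this shows that $\log\bar\jmath-\log j$ is bounded. Lemma~\ref{lem:log} now implies that $\log\bar\jmath$, and hence $\log j$, is integrable.

By Lemma~\ref{lem:swap}, $\log j(v)\le\log p(iv)\le p(iv)$. Since $\nu$ is invariant under $v\mapsto iv$, the functions $\log p$ and $\log\sin\sigma$ are integrable as well, and
\[
\int\log j\,d\nu=\int\log p\,d\nu+\int\log\sin\sigma\,d\nu .
\]
Lemma~\ref{lem:log} for the clock $\tau$ says that the left side is at least $\frac12\int\log p\,d\nu$. This is \eqref{eq:key}. On the other hand $\log\sin\sigma\le0$, and \eqref{eq:mean} gives
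\[
\int\log p\,d\nu\le\int(p-1)\,d\nu\le0 .
\]
So all these inequalities are equalities. It follows that $\sin\sigma=1$ and $p=1$ almost everywhere.
\end{proof}

\section{Applications to rigidity}\label{sec:appl}

We now construct the isometry, prove the two corollaries, and describe an example.

\subsection{Proof of Theorem~\ref{thm:main}}
We use twice the following remark. Let $\Delta_T\ge0$, for $T>0$, be uniformly bounded measurable functions on $T^1\Sigma$ with $\Delta_{T+T'}\ge\Delta_T+\Delta_{T'}\circ\phi_T$ almost everywhere. Then $n\int\Delta_T\,d\nu\le\int\Delta_{nT}\,d\nu$ for all $n$, so each $\Delta_T$ vanishes almost everywhere.

Let $\Psi(v)$ be the $g$-unit vector tangent to $\hat a$ at $R(v)$. Since $\tau$ is monotone with derivative $1$, the remark applies to $\tau(T)-\tau(0)-T$, which is bounded by \eqref{eq:drift}. Together with $\sigma=\pi/2$ this gives, for every $t$ and almost every $v$,
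\begin{equation}\label{eq:intertwine}
\Psi(\phi_tv)=\phi_t\Psi(v),\qquad\Psi(iv)=i\Psi(v).
\end{equation}
Fix $\theta\in\bR$ and set $\Psi_\theta(v):=e^{i\theta}\Psi(e^{-i\theta}v)$.

\smallskip
(1) \emph{The map $\Psi_\theta$ intertwines the geodesic flows almost everywhere.}
By \eqref{eq:intertwine}, $\Psi$ intertwines the flows of $X$ and also those of $H$. It is locally bounded by \eqref{eq:near}. So for every smooth function $F$ on the target we have, in the sense of distributions,
\[
Z(F\circ\Psi)=(ZF)\circ\Psi
\]
for $Z=X$ and $Z=H$. By linearity the same holds for $Z=\cos\theta\,X+\sin\theta\,H$. Take for $F$ the coordinates of a proper embedding in a Euclidean space. We see that along almost every orbit of $Z$, the map $\Psi$ agrees almost everywhere with a locally Lipschitz integral curve of $Z$. The flow of $Z$ is $e^{-i\theta}\phi_te^{i\theta}$, which proves the claim.

\smallskip
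(2) \emph{For almost every $v$ the vector $\Psi_\theta(v)$ is tangent to $\hat a$.}
Let $c$ be the $g$-geodesic with initial vector $\Psi_\theta(v)$. By (1) and \eqref{eq:near}, $d_0(c(t),a(t))\le3D_0$ for all $t$. By \eqref{eq:rough} the functions $\Delta_T(v)=T-d(c(0),c(T))$ are uniformly bounded, and the remark applies to them by the triangle inequality. Hence $c$ is a line. It has the same endpoints as $a$, so it is $\hat a$ by Proposition~\ref{prop:diff}(1).

\smallskip
(3) \emph{The point $R(v)$ depends only on $\pi(v)$.}
The vectors $\Psi_\theta(v)$ and $\Psi_\theta(iv)$ have the same footpoint $R(e^{-i\theta}v)$. By (2) this point lies on $\hat a$ and on $\hat b$, so it is $R(v)$. This holds for every $\theta$ and almost every $v$. Hence $R=\rho\circ\pi$ almost everywhere, for a measurable equivariant map $\rho\colon\wS\to\wS$.

\smallskip
By \eqref{eq:intertwine} and the minimality of $\hat a$, we have $d(\rho(P),\rho(Q))=d_0(P,Q)$ for almost every pair $(P,Q)$. Let $\Omega$ be the conull set of points $P$ for which this holds for almost every $Q$. Given $P,P'\in\Omega$, choose points $Q\to P$ for which it holds with both $P$ and $P'$. Then $\rho(Q)\to\rho(P)$, and so $d(\rho(P),\rho(P'))=d_0(P,P')$.

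Thus $\rho|_\Omega$ extends to an equivariant isometric embedding $(\wS,d_0)\to(\wS,d)$. Its image is closed by completeness and open by invariance of domain, so it is onto. It is smooth by the Myers--Steenrod theorem. It descends to an isometry $(\Sigma,g_0)\to(\Sigma,g)$ that is homotopic, and hence isotopic, to the identity. \qed

\subsection{Conjugacies and Corollary~\ref{cor:conj}}
Let $(\Sigma',g')$ be the other surface. The conjugacy identifies the fundamental groups of the unit tangent bundles, so $\Sigma'$ has genus at least two. Dividing by the centres, which are generated by the fibres, we obtain an isomorphism $\Gamma\to\pi_1(\Sigma')$. It is induced by a diffeomorphism, and we let $g$ be the pullback of $g'$ to $\Sigma$.

The conjugacy sends a shortest closed $g$-geodesic in the class of $\gamma\neq e$ to a closed $g_0$-geodesic of the same length and in the same class. By (F1) this length is $\ell_{g_0}(\gamma)$. Hence $\ell_g=\ell_{g_0}$, and Theorem~\ref{thm:main} applies. \qed

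\subsection{Ergodicity and Corollary~\ref{cor:ergodic}}
Pesin \cite{Pesin} proved that the geodesic flow of a closed surface of genus at least two without focal points is ergodic on the set of vectors with a non-zero Lyapunov exponent. This set has full measure by the proof of Corollary~\ref{cor:regular}. \qed

\subsection{An example}\label{ss:example}
Metrics without focal points that have regions of positive curvature were constructed by Gulliver \cite{Gulliver}. To obtain one that is not Anosov, start with a nonpositively curved metric on $\Sigma$ that contains a flat cylinder. Arrange that on a small disc away from the cylinder the curvature is negative, except at the centre, where it vanishes. A $C^2$-small perturbation, supported in a much smaller concentric disc, makes the curvature positive at the centre.

For a Jacobi field with $J(0)=0$, the quotient $J'/J$ stays positive in nonpositive curvature. It is bounded below by a fixed positive constant whenever the geodesic is about to cross the smaller disc, since the geodesic has then either just started or just crossed the negatively curved annulus. A sufficiently small perturbation therefore creates no focal points. The flat cylinder prevents the flow from being Anosov. So neither \cite{CFF} nor \cite{GLP} applies to this metric, while Theorem~\ref{thm:main} does.

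\end{document}
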